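\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\RE}{\operatorname{Re}}

\title{Transverse Instabilities of Stokes Waves at Every Depth and of Every Order}
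\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Stokes wave of small amplitude $\eps$ can resonate with a pair of oblique waves at any order $p\ge2$. Creedon, Nguyen and Strauss proved that one resonance of order three creates a transverse instability with the longitudinal period of the wave, at all but finitely many depths. They conjectured that the $m$-th member of a family of such resonances creates an instability of order $\eps^{2m+1}$. We show that at every depth, without exception, small Stokes waves have arbitrarily many transverse instabilities with their own longitudinal period. We prove the conjecture for each $m$ outside a finite set of depths, and for all $m$ at once in sufficiently deep water. At infinite depth every oblique resonance, of any order $p$ and any Floquet exponent, is unstable with a growth rate of exact order $\eps^p$. The proofs use no computer assistance.
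\end{abstract}

\maketitle

\section{Introduction}

We study gravity waves on a perfect fluid of depth $h\in(0,\infty]$ in irrotational motion. A \emph{Stokes wave} is a periodic wave that moves in the direction $x$ without change of form and does not depend on the other horizontal variable $y$. The small Stokes waves of period $2\pi$ form an analytic curve, parametrized by the amplitude $\eps$. We are concerned with their instability under perturbations that oscillate in $y$. Such a perturbation is \emph{co-periodic} if it has period $2\pi$ in $x$.

McLean and his collaborators \cite{MMMSY,Mc1,Mc2} computed transverse instabilities and traced them to resonances, which fill a sequence of curves indexed by an order $p\ge2$. The first proofs are due to Creedon, Nguyen and Strauss. They showed that one co-periodic resonance of order three gives a growth rate of order $\eps^3$ at infinite depth \cite{CNS1} and at all but finitely many finite depths \cite{CNS2}. Jiao, Rodrigues, Sun and Yang \cite{JRSY} obtained the rate $\eps^2$ at every finite depth, for perturbations that are not co-periodic. At infinite depth, Berti, Maspero and Radakovic \cite{BMR} described the spectrum near all the McLean curves and reduced instability to a nonvanishing condition. They verified it for $p=2$, and for $p=3$ outside a finite set of points. For purely longitudinal perturbations, Berti, Corsi, Maspero and Ventura \cite{BCMV} treated every order $p$ outside a discrete set of finite depths. To our knowledge, no co-periodic transverse instability of order $p\ge4$ was known at any depth, and none of any order was known at the exceptional depths of \cite{CNS2}.

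Let us introduce the parameters. Put $T=\tanh h$, and choose the unit of time so that the gravity is $g=1/T$. The linear wave speed is then $1$. (To pass to the normalization $g=1$ of \cite{CNS2}, multiply all eigenvalues by $\sqrt T$.) We look for perturbations $e^{\lambda t+i\alpha y}v(x)$, where $e^{-i\mu x}v$ is $2\pi$-periodic and $\beta=\alpha^2>0$. The exponents $\lambda$ are the eigenvalues of the operator $\cL_{\eps,\beta}$ in \eqref{L} below. For $\eps=0$ they are $i(k\pm\om_k)$ with $k\in\mu+\Zz$, where
\[
\ka_k=\sqrt{k^2+\beta},\qquad \om_k=\Omega(\ka_k),\qquad \Omega(r)=\sqrt{g\,r\tanh(hr)} .
\]
A \emph{resonance of order $p\ge2$} is a pair $(j,\beta_*)\in\Rr\times(0,\infty)$ such that
\begin{equation}\label{res}
\om_j+\om_{j+p}=p\qquad\text{at }\beta=\beta_* .
\end{equation}
For $\mu=j$ it gives the double eigenvalue $i\sigma_*$, where $\sigma_*=j+\om_j=j+p-\om_{j+p}$. The left side of \eqref{res} increases with $\beta$. So $j$ determines $\beta_*$, and $j$ ranges over
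\[
I_p(h)=\{j\in\Rr:\ \Omega(|j|)+\Omega(|j+p|)<p\}.
\]
We label the resonance by $(p,j)$. It is co-periodic when $j\in\Zz$, and the number of co-periodic resonances of order $p$ grows like $p^2$. The $m$-th resonance of \cite{CNS2} is $(2m+1,-m-1)$. It is conjectured there that it gives instability at order $\eps^{2m+1}$.

Call a resonance \emph{active} if there are $\Gamma>0$ and $\beta(\eps)\to\beta_*$ such that $\cL_{\eps,\beta(\eps)}$, with $\mu=j$, has an eigenvalue $\lambda(\eps)\to i\sigma_*$ satisfying
\[
\RE\lambda(\eps)=\Gamma|\eps|^p+O(|\eps|^{p+1})\qquad\text{as }\eps\to0 .
\]

\begin{theo}\label{main}\
\begin{itemize}
\item[(i)] If $h=\infty$, every resonance of every order is active.
\item[(ii)] For each pair of integers $p\ge2$ and $j$, there are only finitely many depths $h$ at which $j\in I_p(h)$ and $(p,j)$ is not active.
\item[(iii)] There is $h_0<\infty$ such that, for every $h\ge h_0$ and every $p\ge2$, all co-periodic resonances $(p,j)$ with $-p\le j\le0$ are active.
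\item[(iv)] For every $h\in(0,\infty)$ there is a constant $C_h$ such that, for every $p\ge2$, the resonance $(p,j)$ is active for all $j\in I_p(h)$ with at most $C_hp$ exceptions.
\end{itemize}
\end{theo}

\begin{coro}\label{cor}\
\begin{itemize}
\item[(a)] Let $h\in(0,\infty]$ and $n\ge1$ be arbitrary. Every Stokes wave of sufficiently small nonzero amplitude is unstable under co-periodic perturbations, for all $\alpha$ in $n$ disjoint open intervals.
\item[(b)] For each $m\ge1$, the $m$-th resonance of \cite{CNS2} has a growth rate of exact order $\eps^{2m+1}$ at all but finitely many depths. For $h\in[h_0,\infty]$ this holds for every $m$.
\item[(c)] At all but finitely many depths there is a co-periodic transverse instability with a growth rate of exact order $\eps^2$.
\end{itemize}
\end{coro}

The spectrum near any resonance has the form found in \cite{CNS1,CNS2} for $p=3$. Statements similar to the next one appear in \cite{BCMV,BMR}. We prove it here because we need its coefficient $b$ in a particular form.

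\begin{theo}\label{local}
Fix $h\in(0,\infty]$ and a resonance $(p,j)$. Let $b$ be given by \eqref{chain}, and put
\[
\Gamma=\frac{|b|}{2^{p+1}T\sqrt{\om_j\om_{j+p}}} .
\]
There are real-valued analytic functions $\Sigma,\gamma,d$ of $(\eps,\beta)$ near $(0,\beta_*)$ such that the eigenvalues of $\cL_{\eps,\beta}$ near $i\sigma_*$ are
\begin{equation}\label{eig}
\lambda_\pm=i\Sigma\pm\sqrt{\eps^{2p}\gamma-d^2}.
\end{equation}
At $(0,\beta_*)$ we have $\Sigma=\sigma_*$, $\gamma=\Gamma^2$, $d=0$ and $\p_\beta d>0$. In particular the resonance is active if and only if $b\ne0$.
\end{theo}

Suppose $b\neq0$. Let $\beta(\eps)$ solve $d=0$, and let $d',\Sigma'$ be the $\beta$-derivatives at $(0,\beta_*)$. For $\beta=\beta(\eps)+\theta|\eps|^p$ with fixed $|\theta|<\Gamma/d'$, formula \eqref{eig} gives
\[
\lambda_\pm=i\Sigma(\eps,\beta(\eps))+|\eps|^p\Big(i\Sigma'\theta\pm\sqrt{\Gamma^2-d'^2\theta^2}\Big)+O(|\eps|^{p+1}).
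\]
Thus the unstable eigenvalues approximately trace an ellipse of size $\eps^p$, which flattens to a segment if $\Sigma'=0$.

\begin{rema}
The exceptions in (ii) and (iv) cannot be dropped, because the coefficient of the resonance $(3,-2)$ vanishes at some finite depth \cite[Section 5]{CNS2}. Corollary \ref{cor}(a) says that other co-periodic resonances take over at such a depth. The case $p=2$ of (i) is contained in \cite{BMR}.
\end{rema}

\begin{rema}
We do not count the exceptional depths, and we do not decide whether an inactive resonance has a weaker instability. We also leave open whether, at a fixed depth $h<h_0$, the particular resonances $(2m+1,-m-1)$ are active for all large $m$. The required smallness of $\eps$ depends on the depth and on the resonance.
\end{rema}

We now describe the proof. As observed in \cite{BCMV} for longitudinal perturbations, $b$ involves only the highest harmonic in each Taylor coefficient of the wave. It is therefore a sum over chains of entries of a triangular matrix, as in the theory of Hill's equation \cite{LK}. The difficulty is to exclude cancellation in this sum. Our main observation is that, when the surface is parametrized by the travel time of a fluid particle, \emph{all the terms have the same sign} at infinite depth. This comes from a Riccati equation for the Dirichlet--Neumann operator, an algebraic version of the classical factorization in \cite{LU}. It gives (i), and a finiteness theorem for exponential equations then gives (ii).

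At finite depth the sign pattern can fail. However, it reappears when $h$ and $p$ are large, which gives (iii). At \emph{every} depth it also reappears on the analytic continuation of the McLean curve to large negative values of $\beta$. Analyticity along the physical curve was used in \cite{JRSY,BMR}. Going beyond it gives a lower bound at one point, and Jensen's formula then allows only $O(p)$ zeros. This is fewer than the number of co-periodic resonances.

Section 2 reformulates the linearized problem as a scalar equation. Section 3 reduces it to a $2\times2$ matrix and proves Theorem \ref{local}. Section 4 expresses $b$ at all orders and derives the Riccati equation. Section 5 proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Transverse perturbations of Stokes waves}

\subsection{Stokes waves}
In a frame moving with speed $c$, the elevation $\eta$ and the surface value $\psi$ of the velocity potential satisfy
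\begin{equation}\label{ww}
\p_t\eta=c\p_x\eta+G(\eta)\psi,\qquad
\p_t\psi=c\p_x\psi-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\psi\cdot\nabla\eta)^2}{2(1+|\nabla\eta|^2)}-g\eta ,
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator \cite{CS,La}. We use the following classical result; see \cite[Section 2.1]{CNS2} for $h<\infty$ and \cite{BMV} for $h=\infty$.

\begin{theo}
For $h\in(0,\infty]$ and $s>5/2$ there is a family $(\eta,\psi,c)\in H^s(\T)\times H^s(\T)\times\Rr$ of steady solutions of \eqref{ww}, independent of $y$ and analytic in $\eps$ near $0$. The function $\eta$ is even, $\psi$ is odd, $\eta=\eps\cos x+O(\eps^2)$, $\psi=O(\eps)$ and $c=1+O(\eps^2)$.
\end{theo}

From now on $(\eta,\psi,c)$ is this family, with $s$ large. The surface velocity $(V,B)$ is determined by
\begin{equation}\label{VB}
\psi'=V+B\eta',\qquad G(\eta)\psi=B-V\eta'.
\end{equation}
In terms of $u=c-V$, the steady equations are
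\begin{equation}\label{steady}
B=-u\eta',\qquad u^2(1+\eta'^2)=c^2-2g\eta .
\end{equation}
We also put $a=g-uB'=g+u(u\eta')'$. The functions $u$ and $a$ are real and even.

\subsection{Linearization and the Dirichlet--Neumann operator}
Let $H^s_\mu=e^{i\mu x}H^s(\T)$. For $f\in H^{3/2}_\mu$ we have $G(\eta)(fe^{i\alpha y})=e^{i\alpha y}\cG f$, where
\[
\cG f=(\p_z\vartheta-\eta'\p_x\vartheta)|_{z=\eta}.
\]
Here $\vartheta$ is the $H^2$ solution, with Floquet exponent $\mu$, of $\Delta_{x,z}\vartheta=\beta\vartheta$ in $-h<z<\eta(x)$, with $\vartheta=f$ on the surface and $\p_z\vartheta=0$ on the bottom if there is one. In Alinhac's good unknowns, the linearization of \eqref{ww} is generated by
\begin{equation}\label{L}
\cL_{\eps,\beta}=\begin{bmatrix}\p_x(u\,\cdot)&\cG\\-a&u\p_x\end{bmatrix};
\end{equation}
see \cite[Section 2.2]{CNS2}. We take eigenfunctions in $H^1_\mu\times H^2_\mu$. For $\mu=0$, the operator of the same name in \cite{CNS2} is conjugate to \eqref{L} by a change of variables.

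\begin{lemm}\label{DN}
For $\beta_*>0$, the operator $\cG:H^{3/2}_\mu\to H^{1/2}_\mu$ is analytic in $(\eps,\beta)$ near $(0,\beta_*)$. For real parameters it is symmetric and commutes with $f\mapsto\overline{f(-\cdot)}$.
\end{lemm}

\begin{proof}
Flatten the domain by $(x,z)\mapsto(x,z+\chi(z)\eta(x))$, where $\chi$ is smooth, $\chi(0)=1$, and $\chi$ is supported in $z>-\min(h,1)$. The boundary value problem becomes an analytic family of bounded operators, from the $H^2$ functions that satisfy the bottom condition to $L^2\times H^{3/2}_\mu$. At $(0,\beta_*)$ this operator is an isomorphism, by Fourier series and $\beta_*>0$. So its inverse is analytic, and hence so is $\cG$. The symmetries follow from Green's formula and the evenness of $\eta$.
\end{proof}

\subsection{Banded series}
A formal series $f=\sum\eps^nf_n(x)$ is \emph{banded} if each $f_n$ is a trigonometric polynomial of degree at most $n$. A series of operators $A=\sum\eps^nA_n$ is banded if $A_ne^{ikx}$ is a combination of the $e^{ilx}$ with $|l-k|\le n$. Write $\hat f_n(n)$ for the coefficient of $e^{inx}$ in $f_n$, and $(A_n)_{lk}$ for the coefficient of $e^{ilx}$ in $A_ne^{ikx}$. The \emph{top parts} are
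\[
f^\sharp=\sum_{n\ge0}2^n\hat f_n(n)X^n,\qquad A^\sharp X^k=\sum_{n\ge0}2^n(A_n)_{k+n,k}X^{k+n}.
\]
The formal variable $X$ stands for $\frac\eps2e^{ix}$. Products of banded series are banded, and so is $A^{-1}$ if $A_0$ is invertible. A product reaches its highest harmonic only when every factor does. Hence $(AA')^\sharp=A^\sharp A'^\sharp$. Also $\p_x^\sharp=iX\p_X$, $c^\sharp=1$, and multiplication by $f$ has as top part multiplication by $f^\sharp$. If $f$ is analytic in $\eps$ with values in $C(\T)$, then $f^\sharp$ converges near $X=0$ by Cauchy's estimates.

Put $\varrho_k=e^{-2h\ka_k}$, with $\varrho_k=0$ if $h=\infty$. The functions
\[
\vartheta_k=e^{ikx}\big(e^{\ka_kz}+\varrho_ke^{-\ka_kz}\big)
\]
solve the interior equation and the bottom condition. Therefore
\begin{equation}\label{GT}
\cG\cT=\cN,\qquad\text{where}\quad \cT e^{ikx}=\vartheta_k|_{z=\eta},\quad \cN e^{ikx}=(\p_z\vartheta_k-\eta'\p_x\vartheta_k)|_{z=\eta}.
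\end{equation}
The same identity holds for $\beta=\mu=0$ with $G(\eta)$ in place of $\cG$. This is the recursion of Craig and Sulem \cite{CS}. The next fact is well known; compare \cite{BCMV}.

\begin{lemm}
The series $\eta,\psi,u,a$ and $\cG$ are banded.
\end{lemm}

\begin{proof}
The term $\cT_0$ is an invertible Fourier multiplier. So \eqref{GT} shows that $\cG$ and $G(\eta)$ are banded up to order $n$ whenever $\eta$ is. Suppose $\eta$ and $\psi$ are banded up to order $n-1$. By \eqref{ww}, the functions $\eta_n'+G(0)\psi_n$ and $\psi_n'-g\eta_n$ then have degree at most $n$. This system is invertible on each mode $|k|\ge2$, because $k^2>g|k|\tanh(h|k|)$. Hence $\eta_n$ and $\psi_n$ have degree at most $n$. The claim for $u$ and $a$ follows from \eqref{VB}.
\end{proof}

\subsection{The reformulated instability problem}
The second row of $\cL_{\eps,\beta}v=i\sigma v$ gives $v_1=a^{-1}(u\p_x-i\sigma)v_2$. Thus $i\sigma$ is an eigenvalue if and only if
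\begin{equation}\label{M}
\cM=\cG+(\p_xu-i\sigma)\,a^{-1}(u\p_x-i\sigma):H^2_\mu\to H^0_\mu
\end{equation}
has a nontrivial kernel. Here $\p_xu$ denotes the operator $\p_x(u\,\cdot)$. The operator $\cM$ is analytic in $(\sigma,\eps,\beta)$ and banded. For real parameters it is symmetric and commutes with $f\mapsto\overline{f(-\cdot)}$. At $\eps=0$ it is the Fourier multiplier $T(\om_k^2-(k-\sigma)^2)$.

\section{Resonance condition and the reduced matrix}

\subsection{Resonance condition}
Fix a resonance $(p,j)$ and take $\mu=j$.

\begin{lemm}\label{diag}
At $\beta=\beta_*$, the quantity $\om_k^2-(k-\sigma_*)^2$, for $k\in j+\Zz$, vanishes only at $k=j$ and $k=j+p$. It is positive for $j<k<j+p$.
\end{lemm}

\begin{proof}
The function $\Omega$ is increasing, $\Omega(r)/r$ is strictly decreasing, and $\Omega(1)=1$. So $\Omega(r+1)<\Omega(r)+1$ for $r>0$. Since $|\ka_{k+1}-\ka_k|\le1$, we get $|\om_{k+1}-\om_k|<1$. Both sequences $k\pm\om_k$ are therefore strictly increasing on $j+\Zz$. The quantity in the lemma equals $(k+\om_k-\sigma_*)(\sigma_*-k+\om_k)$. Its first factor increases and vanishes at $j$. Its second factor decreases and vanishes at $j+p$.
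\end{proof}

\subsection{Lyapunov--Schmidt reduction}
Let $\Pi$ be the orthogonal projection onto the span of $e^{ijx}$ and $e^{i(j+p)x}$, and let $\Pi^\perp=1-\Pi$. By Lemma \ref{diag}, the operator $\Pi^\perp\cM\Pi^\perp$ has an analytic inverse on the range of $\Pi^\perp$, for $(\sigma,\eps,\beta)$ near $(\sigma_*,0,\beta_*)$. Put
\[
\mathcal S=\Pi-(\Pi^\perp\cM\Pi^\perp)^{-1}\Pi^\perp\cM\Pi,\qquad \sM=\cM\mathcal S=\Pi\cM\mathcal S .
\]
We regard $\sM$ as a $2\times2$ matrix. The operator $\cM$ has a kernel exactly when $\det\sM=0$. For real parameters $\sM$ is real and symmetric, so $\sM_{12}=\sM_{21}$ identically. Since $\mathcal S$ and $\sM$ are banded,
\[
\sM_{21}=(\eps/2)^p\,\mathsf m(\sigma,\eps,\beta)
\]
with $\mathsf m$ analytic. We define $b=\mathsf m(\sigma_*,0,\beta_*)$. Taking top parts in $\cM\mathcal S=\sM$ at $(\sigma_*,\beta_*)$, we obtain
\begin{equation}\label{obstruction}
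\cM^\sharp\phi=b\,X^{j+p},\qquad\text{where}\quad\phi=\mathcal S^\sharp X^j=X^j(1+O(X)).
\end{equation}
Formula \eqref{chain} will be deduced from this identity.

\begin{proof}[Proof of Theorem \ref{local}]
At $(\sigma_*,0,\beta_*)$ the diagonal entries of $\sM$ vanish, with $\sigma$-derivatives $-2T\om_j$ and $2T\om_{j+p}$. Hence $\sM_{ii}=e_i\cdot(\sigma-\sigma_i(\eps,\beta))$, with real analytic $e_i$ and $\sigma_i$. At that point $e_1e_2=-4T^2\om_j\om_{j+p}$. Moreover $\sigma_1(0,\beta)=j+\om_j$ and $\sigma_2(0,\beta)=j+p-\om_{j+p}$. The equation $\det\sM=0$ becomes
\begin{equation}\label{char}
(\sigma-\sigma_1)(\sigma-\sigma_2)+\eps^{2p}\mathsf n=0,\qquad \mathsf n=-\frac{\mathsf m^2}{4^pe_1e_2},\qquad \mathsf n(\sigma_*,0,\beta_*)=\Gamma^2 .
\end{equation}
Let $\cW$ be the Weierstrass polynomial of the left side, which is monic of degree two in $\sigma$. Weierstrass division gives $\mathsf n=q\cW+r_0+r_1(\sigma-\sigma_*)$. Here $r_0,r_1$ are real analytic in $(\eps,\beta)$ and $r_0(0,\beta_*)=\Gamma^2$. The monic quadratic
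\[
(\sigma-\sigma_1)(\sigma-\sigma_2)+\eps^{2p}\big(r_0+r_1(\sigma-\sigma_*)\big)
\]
is then divisible by $\cW$, so it equals $\cW$. Put $\bar\sigma=\frac12(\sigma_1+\sigma_2)$. Completing the square gives \eqref{eig} with
\[
d=\tfrac12(\sigma_1-\sigma_2),\qquad \Sigma=\bar\sigma-\tfrac12\eps^{2p}r_1,\qquad \gamma=r_0+r_1(\bar\sigma-\sigma_*)-\tfrac14\eps^{2p}r_1^2 .
\]
At $\eps=0$ we have $\p_\beta d=\frac12\p_\beta(\om_j+\om_{j+p})>0$. If $b\ne0$, the curve $d=0$ shows that the resonance is active. If $b=0$, then $|\RE\lambda_\pm|\le|\eps|^p|\gamma|^{1/2}=o(|\eps|^p)$ as $(\eps,\beta)\to(0,\beta_*)$.
\end{proof}

\section{Expansions to all orders}

\subsection{The top part of the Stokes wave}
Since $u^\sharp=1+O(X)$, there is a unique convergent change of variable $Y=X+O(X^2)$ such that
\[
D:=Y\p_Y=u^\sharp X\p_X .
\]
This is the top part of the parametrization by travel time. In particular $(u\p_x)^\sharp=iD$ and $D\log X=u^\sharp$. We regard
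\[
Z=\eta^\sharp,\quad U=u^\sharp,\quad P=U+DZ,\quad Q=U-DZ,\quad R=U/a^\sharp,\quad S=1/P
\]
as power series in $Y$. They converge near $0$ and have real coefficients. From now on $f_n$ denotes the coefficient of $Y^n$ in $f$, and $\|f\|_r=\sum|f_n|r^n$. When $f_0=1$, we put $E_f=Y\exp\big(\sum_{n\ge1}f_nY^n/n\big)$. Finally, let $\delta=e^{-2h}\in[0,1)$, so that $g=(1+\delta)/(1-\delta)$.

\begin{lemm}\label{wave}
The series $Z=Y+O(Y^2)$, $P=1+O(Y)$ and $Q=1+O(Y)$ are the unique formal solution of
\begin{equation}\label{system}
PQ=1-2gZ,\qquad P-Q=2DZ,\qquad P=Q\circ E_P^{-1}\circ(\delta E_Q).
\end{equation}
Moreover $R=P/(g-DP)$, and the following hold.
\begin{itemize}
\item[(i)] The coefficients of $Z,P,Q,R,S$ are rational functions of $\delta$ with no poles in $[0,1)$. We have $P_1+Q_1=-2g$.
\item[(ii)] If $h=\infty$, then $P=R=S=1$ and $Q=1-2Y$.
\item[(iii)] For every $r>0$, the norms $\|\cdot\|_r$ of $P-1$, $R-1$, $S-1$ and $Q-1+2Y$ tend to $0$ as $h\to\infty$.
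\end{itemize}
\end{lemm}

\begin{proof}
The top parts of \eqref{steady} give $iB^\sharp=DZ$ and $U^2-(DZ)^2=1-2gZ$. This is the first equation in \eqref{system}, and the second holds by definition. Also $a^\sharp=g-D^2Z$, so
\[
2\big(Pa^\sharp-U(g-DP)\big)=g(P-Q)+D(PQ)=0 .
\]
This proves the formula for $R$.

For the third equation, use \eqref{GT} with $\beta=\mu=0$. Write $\psi=\cT\varphi$, where $\varphi$ is a banded formal series, and let $\varphi^\sharp=\sum c_nX^n$. By \eqref{VB} and \eqref{GT}, the series $V$ and $B$ are obtained from $\varphi$ by replacing $e^{ikx}$ with the surface values of $\p_x\vartheta_k$ and $\p_z\vartheta_k$. Hence
\[
V^\sharp=\sum_{n\ge1} inc_nX^n(e^{nZ}+\delta^ne^{-nZ}),\qquad B^\sharp=\sum_{n\ge1} nc_nX^n(e^{nZ}-\delta^ne^{-nZ}).
\]
With $W(s)=2i\sum nc_ns^n$, it follows that
\[
Q=1-V^\sharp-iB^\sharp=1-W(Xe^Z),\qquad P=1-V^\sharp+iB^\sharp=1-W(\delta Xe^{-Z}).
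\]
Applying $D\log$ shows that $Xe^Z=E_P$ and $Xe^{-Z}=E_Q$. Eliminating $W$ gives the third equation.

At order one, \eqref{system} gives $P_1=1-g$ and $Q_1=-1-g$. At order $n\ge2$ it expresses
\[
P_n+Q_n+2gZ_n,\qquad P_n-Q_n-2nZ_n,\qquad P_n-\delta^nQ_n
\]
as polynomials in $\delta$ and the earlier coefficients. The determinant of this linear system is $\pm2\big(n(1+\delta^n)-g(1-\delta^n)\big)$. It is nonzero because $n>g\tanh(nh)$. This proves uniqueness and (i). For $\delta=0$ the triple $Z=Y$, $P=1$, $Q=1-2Y$ solves \eqref{system}, which proves (ii).

For (iii), work in the Banach algebra with norm $\|\cdot\|_r$. Let $(P,\delta)$ be close to $(1,0)$, with $P_0=1$. Eliminating $Q$ from the first two equations gives
\[
(D-1)Z=\tfrac12(P-1/P)+(g/P-1)Z .
\]
We impose $Z=Y+O(Y^2)$, and we impose this equation only at orders $n\ge2$. There $(D-1)^{-1}$ has norm one, while $g/P-1$ is small. So $Z$, and then $Q=(1-2gZ)/P$, are analytic functions of $(P,\delta)$.

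Since $E_P$ is close to $Y$, the function $Q\circ E_P^{-1}$ is bounded and holomorphic on the disc of radius $r/2$, and it depends analytically on $(P,\delta)$. The norm $\|\delta E_Q\|_r$ is small. Hence the right side of the third equation is analytic in $(P,\delta)$, and it equals $1$ when $\delta=0$. The implicit function theorem gives a solution with $\|P-1\|_r=O(\delta)$.

The omitted equation is $P_1-Q_1=2$. It follows from $P_1+Q_1=-2g$ and $P_1=\delta Q_1$. By uniqueness we have constructed the solution of \eqref{system}. This proves (iii) for $P,Q,S$. For $R$, apply it with a larger $r$ to control $DP$.
\end{proof}

\subsection{The coefficient $b$}
Let $\cV$ be the space of series $Y^j\sum_{n\ge0} c_nY^n$, taken modulo $Y^{j+p+1}$. In the rest of the paper the indices $k,l,m$ range over $\{j,j+1,\dots,j+p\}$, and $n=l-k$. Operators on $\cV$ are written as lower triangular matrices in the basis $Y^k$. By \eqref{M},
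\begin{equation}\label{Ltop}
L:=U\cM^\sharp=N-(D-\sigma)R(D-\sigma),\qquad N:=U\cG^\sharp .
\end{equation}
Put $e_k^\pm=X^ke^{\pm\ka_kZ}$. By \eqref{GT}, the operator $N$ is determined by
\begin{equation}\label{N}
N(e_k^++\varrho_ke_k^-)=(\ka_kU+kDZ)e_k^++\varrho_k(-\ka_kU+kDZ)e_k^- .
\end{equation}
Let $\tau(x)=\sqrt x\tanh(h\sqrt x)$. The entries of $L$ are
\begin{equation}\label{entries}
L_{kk}=\tau(\ka_k^2)-T(k-\sigma)^2,\qquad L_{lk}=N_{lk}-(l-\sigma)(k-\sigma)R_n\quad(l>k).
\end{equation}
Define
\begin{equation}\label{D}
\cD=\sum_{j=k_0<k_1<\dots<k_q=j+p}(-1)^{q-1}\prod_{i=1}^qL_{k_ik_{i-1}}\prod_{m\notin\{k_0,\dots,k_q\}}L_{mm}.
\end{equation}

\begin{prop}\label{formula}
At a resonance, with $(\sigma,\beta)=(\sigma_*,\beta_*)$, we have $L_{mm}>0$ for $j<m<j+p$, and
\begin{equation}\label{chain}
b=\cD\Big/\prod_{j<m<j+p}L_{mm}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{diag}, the first and last diagonal entries vanish and the others are positive. Since $X=Y+O(Y^2)$ and $U=1+O(Y)$, identity \eqref{obstruction} says that $L\phi=bY^{j+p}$ in $\cV$. Here $\phi=\sum\phi_kY^k$ and $\phi_j=1$. Thus
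\[
\phi_m=-L_{mm}^{-1}\sum_{k<m}L_{mk}\phi_k\quad(j<m<j+p),\qquad b=\sum_{k<j+p}L_{j+p,k}\phi_k .
\]
Repeated substitution gives \eqref{chain}.
\end{proof}

We shall also use \eqref{Ltop}--\eqref{D} as \emph{definitions} for other values of $(j,\beta,\sigma)$, including complex ones, with $X^k=Y^k(X/Y)^k$. After division by $1+\varrho_k$, the basis vector in \eqref{N} is
\[
X^k\big(\cosh(\ka_kZ)+\tau(\ka_k^2)\,\ka_k^{-1}\sinh(\ka_kZ)\big)=Y^k(1+O(Y)),
\]
and the right side has a similar form. It follows that
\begin{equation}\label{poly}
\text{$\cD$ is a polynomial in $j,\beta,\sigma$ and the numbers $\tau(k^2+\beta)$.}
\end{equation}
Its coefficients are rational functions of $\delta$ with no poles in $[0,1)$.

\subsection{A Riccati equation}
Let $N^0$ be defined by \eqref{N} with all the $\varrho_k$ replaced by $0$. Thus $N^0$ keeps the Stokes wave of depth $h$ but ignores the effect of the bottom on the perturbation. Write $N^0=K-F$, where $K=\operatorname{diag}(\ka_k)$ and $F$ is strictly lower triangular.

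\begin{prop}\label{riccati}
For $l>k$ we have
\begin{equation}\label{rec}
(\ka_l+\ka_k-n)F_{lk}=s_{lk}+\sum_{k<m<l}F_{lm}F_{mk}+\mathcal E_{lk},
\end{equation}
where, with $\tilde S=S-1$,
\[
s_{lk}=-\beta Q_n+(\ka_l-l)(\ka_k+k)S_n,\qquad \mathcal E=F\tilde SF-F\tilde S(K+D)-(K-D)\tilde SF .
\]
\end{prop}

\begin{proof}
We have $N^0e_k^+=(\ka_kU+kDZ)e_k^+$ and $De_k^+=(kU+\ka_kDZ)e_k^+$. Let $A_\pm$ be diagonal in the basis $e_k^+$, with eigenvalues $\ka_k\pm k$. Then $N^0+D=PA_+$, $N^0-D=QA_-$ and $A_-A_+=\beta$. Consequently
\[
(N^0-D)\,S\,(N^0+D)=\beta Q .
\]
Substitute $N^0=K-F$ and $S=1+\tilde S$, and take the $(l,k)$ entry.
\end{proof}

\begin{lemm}\label{bottom}
Suppose that $\cK\ge1+\max_k(|k|+|\ka_k|)$ and $\varrho:=\max_k|\varrho_k|\le\frac12$. Then, for $l\ge k$,
\[
|N_{lk}|\le(C\cK)^{n+1},\qquad |N_{lk}-N^0_{lk}|\le\varrho\,(C\cK)^{n+1}.
\]
The constant $C$ depends only on $h$, and it stays bounded as $h\to\infty$.
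\end{lemm}

\begin{proof}
For small $r$ we have $\|U-1\|_r+\|DZ\|_r+\|Z\|_r+\|\log(X/Y)\|_r\le Cr$. By Lemma \ref{wave}(iii), this is uniform for large $h$. Give $\cV$ the norm $\sum|c_k|r^{k-j}$ with $r=c'/\cK$, where $c'$ is a small constant. Define
\[
\mathsf T^\pm Y^k=e_k^\pm,\qquad \mathsf N^\pm Y^k=(\pm\ka_kU+kDZ)e_k^\pm,\qquad \boldsymbol\varrho=\operatorname{diag}(\varrho_k).
\]
Then $\|\mathsf T^\pm-1\|\le\frac18$ and $\|\mathsf N^\pm\|\le C\cK$. So $\mathsf T=\mathsf T^++\mathsf T^-\boldsymbol\varrho$ satisfies $\|\mathsf T^{-1}\|\le4$. We have
\[
N=(\mathsf N^++\mathsf N^-\boldsymbol\varrho)\mathsf T^{-1},\qquad N^0=\mathsf N^+(\mathsf T^+)^{-1},\qquad N-N^0=(\mathsf N^--N^0\mathsf T^-)\boldsymbol\varrho\,\mathsf T^{-1}.
\]
The lemma follows, because any operator $A$ on $\cV$ satisfies $|A_{lk}|\le\|A\|r^{-n}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Theorem \ref{local} and Proposition \ref{formula}, a resonance is active if and only if $\cD\ne0$.

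\subsection{Infinite depth}
\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $h=\infty$. By Lemma \ref{wave}(ii) we have $N=N^0$, $\mathcal E=0$, and $L_{lk}=-F_{lk}$ for $l>k$. The recursion \eqref{rec} becomes
\begin{equation}\label{deep}
F_{k+1,k}=\frac{2\beta}{\ka_{k+1}+\ka_k-1},\qquad F_{lk}=\frac1{\ka_l+\ka_k-n}\sum_{k<m<l}F_{lm}F_{mk}\quad(n\ge2).
\end{equation}
Since $\beta>0$, we have $\ka_l+\ka_k>|l|+|k|\ge n$. By induction on $n$, every $F_{lk}$ is positive. Hence every term of \eqref{D} is negative, and $b<0$.
\end{proof}

\begin{rema}
As a check, take $(p,j)=(3,-2)$, for which $\beta_*\approx2.7275$. Formulas \eqref{deep} and \eqref{chain} give $b\approx-11.842$ and $\Gamma\approx0.4948$. This agrees with the value $0.49476\ldots$ obtained by computer algebra in \cite{CNS1,CNS2}.
\end{rema}

\subsection{A fixed resonance at varying depth}
We use the following case of the o-minimality of the real exponential field \cite{Kh,Wi}. Consider a subset of $\Rr^d$ defined by finitely many polynomial equations and inequalities in the coordinates and their exponentials. Then its projection on a coordinate axis is a finite union of points and intervals.

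\begin{proof}[Proof of Theorem \ref{main}(ii)]
For an integer $k$, the quantity $\Omega(|k|)^2=|k|\tanh(h|k|)/\tanh h$ is nonincreasing in $h$. So the set of $h\in(0,\infty]$ for which $j\in I_p(h)$ is either empty or an interval $(h_1,\infty]$. Consider the second case. The left side of \eqref{res} has positive $\beta$-derivative. Thus $\beta_*$ and $\sigma_*$ are analytic on $(h_1,\infty)$ and continuous at $h=\infty$. By \eqref{poly}, the same is true of $\cD$. By part (i), $\cD$ is nonzero for large $h$, so it vanishes on no interval.

Now introduce $h$, $\beta$, $\sigma$, $\ka_k$, $\om_k$ and $h\ka_k$ as coordinates. After clearing denominators, their defining relations, \eqref{res} and the equation $\cD=0$ form a system of the kind described above. Hence the zero set of $\cD$ in $(h_1,\infty)$ is a finite union of points and intervals. It contains no interval of positive length, so it is finite.
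\end{proof}

\subsection{Persistence of the signs}
The next lemma shows that the argument for (i) survives whenever the first harmonic dominates the source $s_{lk}$. Its constants do not depend on $p$. We write $A\sim A'$ for $A/A'\to1$.

\begin{lemm}\label{signs}
Consider a sequence of real data $(h,p,j,\beta,\sigma)$ with all $\ka_k>0$, in which $h<\infty$ is fixed or tends to infinity. Suppose there are numbers $\ka\to\infty$ and $\Theta\in\Rr$, $|\Theta|\ge1$, depending on the data, such that the following hold uniformly in the indices.
\begin{itemize}
\item[(a)] $\ka_k\sim\ka$, $\ p+|k-\sigma|=O(\ka^{1/2})$, and $|k|=O(\ka^2)$.
\item[(b)] $s_{k+1,k}\sim\ka^2\Theta$.
\item[(c)] For every $\nu>0$, eventually
\[
|s_{lk}|\le\ka^2(\nu|\Theta|)^n\quad(n\ge2),\qquad \Big(1+\max_k\frac{|k|}\ka\Big)|S_n|+|R_n|\le(\nu|\Theta|)^n\quad(n\ge1).
\]
\item[(d)] $L_{mm}\ge0$ for $j<m<j+p$.
\end{itemize}
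Then eventually $|\cD|\ge1$.
\end{lemm}

\begin{proof}
Fix a small $\nu\le1/500$. Put $f_{lk}=F_{lk}/(\ka\Theta^n)$ and $\Xi_{lk}=\sum_{k<m<l}f_{lm}f_{mk}$. By (a), we have $(\ka_l+\ka_k-n)/\ka\to2$ uniformly, so we may assume that this ratio is in $[1,3]$. For $n=1$ we have $\mathcal E_{lk}=0$, and (b) gives $f_{k+1,k}\ge\frac13$. We claim that
\begin{equation}\label{claim}
f_{lk}\ge\tfrac16\,\Xi_{lk}>0\qquad(n\ge2).
\end{equation}
Keeping only the first or the last term of $\Xi_{lk}$, we see that \eqref{claim} implies
\begin{equation}\label{harnack}
f_{lk}\ge\tfrac1{18}\max(f_{l,k+1},f_{l-1,k})\quad(n\ge2),\qquad f_{lk}\ge18^{-n}\quad(n\ge1).
\end{equation}

Assume \eqref{claim}, and hence \eqref{harnack}, for all differences smaller than $n$. Divide \eqref{rec} by $\ka^2\Theta^n$. By (c), the terms other than $\Xi_{lk}$ on the right have total modulus at most
\[
\nu^n+\sum_{k<m'<m<l}f_{lm}\nu^{m-m'}f_{m'k}+2\sum_{k<m<l}\big(f_{lm}\nu^{m-k}+\nu^{l-m}f_{mk}\big).
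\]
By \eqref{harnack},
\[
\nu^n\le(18\nu)^nf_{l,k+1}f_{k+1,k},\qquad f_{m'k}\le18^{m-m'}f_{mk},\qquad \nu^{m-k}\le18\nu f_{mk},\qquad \nu^{l-m}\le18\nu f_{lm}.
\]
So the total is at most
\[
\Big((18\nu)^2+\frac{18\nu}{1-18\nu}+72\nu\Big)\Xi_{lk}\le\tfrac12\,\Xi_{lk}.
\]
This proves \eqref{claim}. In particular $\Theta^{-n}F_{lk}\ge18^{-n}\ka$.

We next compare $L_{lk}$ with $-F_{lk}$, using \eqref{entries}. By (a) and (c), if $\nu$ is small enough,
\[
|\Theta^{-n}(l-\sigma)(k-\sigma)R_n|\le C\ka\nu^n\le\tfrac14\,18^{-n}\ka .
\]
Lemma \ref{bottom} applies with $\cK=O(\ka^2)$ and $\varrho\le e^{-h\ka}$. Since $n=O(\ka^{1/2})$, it gives
\[
18^n|N_{lk}-N^0_{lk}|\le\exp\big(C\ka^{1/2}\log\ka-h\ka\big)\to0 .
\]
Therefore, eventually,
\[
-\Theta^{-n}L_{lk}\ge\tfrac12\,18^{-n}\ka\qquad\text{for all }l>k .
\]
By (d), every term of $-\Theta^{-p}\cD$ is nonnegative. The term with $q=p$ is at least $(\ka/36)^p\ge1$.
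\end{proof}

\subsection{Large depth}
\begin{proof}[Proof of Theorem \ref{main}(iii)]
For integers $k$ we have $\Omega(|k|)\le|k|$, with equality only if $|k|\le1$. So every integer pair $(p,j)$ with $-p\le j\le0$ is a resonance at every depth, except for $(2,-1)$, which never is.

Suppose that (iii) fails. Then there is a sequence of such resonances with $\cD=0$ and finite depths $h\to\infty$. By (i) and the continuity of $\cD$ at $h=\infty$, no pair $(p,j)$ occurs infinitely often. Hence $p\to\infty$.

We check the hypotheses of Lemma \ref{signs} with $\ka=p^2/4$ and $\Theta=2$. We have $|k|\le p$ and $|k-\sigma_*|\le p$. One of $\om_j,\om_{j+p}$ is at least $p/2$, so one of the $\ka_k$ is at least $Tp^2/4$. All the $\ka_k$ lie within $p$ of $\sqrt{\beta_*}$. Thus $\ka_k\sim\sqrt{\beta_*}$ and $\om_k\sim\beta_*^{1/4}$, and \eqref{res} gives $\ka_k\sim\ka$ and $\beta_*\sim\ka^2$. This proves (a). Conditions (b) and (c) follow from Lemma \ref{wave}(iii) with $r$ large. Condition (d) follows from Proposition \ref{formula}. So $\cD\ne0$ eventually, which is a contradiction.
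\end{proof}

\subsection{Arbitrary depth}
Fix $h<\infty$. All constants in this subsection may depend on $h$. The function $\tau$ is meromorphic on $\mathbb C$. It is analytic with positive derivative on a neighborhood of $[0,\infty)$ in $\Rr$. Hence
\[
H(w)=\tau^{-1}(Tw^2)\ge0
\]
is real analytic on $\Rr$. Since $x-\tau(x)^2=x/\cosh^2(h\sqrt x)$, we have
\begin{equation}\label{H}
T^2w^4\le H(w)\le T^2w^4+C\qquad(w\in\Rr).
\end{equation}
For $\zeta\in\Rr$, put $w_\pm=\zeta\pm p/2$ and
\begin{equation}\label{curve}
j=\frac{H(w_+)-H(w_-)}{2p}-\frac p2,\qquad \beta=H(w_-)-j^2,\qquad \sigma=j-w_- .
\end{equation}
For $k=j+i$ with $0\le i\le p$, we then have $k-\sigma=w_-+i$ and
\begin{equation}\label{interp}
\ka_k^2=\Big(1-\frac ip\Big)H(w_-)+\frac ip\,H(w_+)-i(p-i).
\end{equation}
Every resonance of order $p$ is of the form \eqref{curve}, with $w_-=-\om_j$ and $w_+=\om_{j+p}$, and hence with $|\zeta|<p/2$. Different resonances have different values of $\zeta$. Thus \eqref{curve} continues the McLean curve to all real $\zeta$.

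Write $\cD_p(\zeta)$ for the value of $\cD$ at \eqref{curve}. No $\ka_k^2$ is constant in $\zeta$, since each tends to infinity with $\zeta$. So by \eqref{poly}, $\cD_p$ is meromorphic in a connected complex neighborhood of $\Rr$.

\begin{lemm}\label{lower}
We have $|\cD_p(\zeta)|\ge1$ in each of the following cases:
\begin{itemize}
\item[(A)] $p\ge2$ is fixed and $\zeta>0$ is sufficiently large;
\item[(B)] $\zeta=\sqrt p$ and $p$ is sufficiently large.
\end{itemize}
\end{lemm}

\begin{proof}
We apply Lemma \ref{signs} along any sequence with $\zeta\to\infty$ in either case. Put
\[
\ka=T(\zeta^2+p^2/4),\qquad \Lambda=2T\zeta,\qquad \Theta=-2g\Lambda^2 .
\]
In both cases $p\zeta=o(\ka)$, so $Tw_\pm^2\sim\ka$. By \eqref{H} and \eqref{interp}, $\ka_k\sim\ka$. We have
\begin{equation}\label{diff}
T^2(w_+^4-w_-^4)=4Tp\zeta\ka ,
\end{equation}
so $k=\Lambda\ka+O(p)\sim\Lambda\ka$. Since $\Lambda=O(\ka^{1/2})$ and $|k-\sigma|\le w_+$, condition (a) holds.

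Because $\Lambda\to\infty$, both $\beta=\ka_k^2-k^2$ and $(\ka_l-l)(\ka_k+k)$ are asymptotic to $-\Lambda^2\ka^2$. Since $Q_1-S_1=Q_1+P_1=-2g$, we get $s_{k+1,k}\sim-2g\Lambda^2\ka^2$. This is (b).

The series $Q,R,S$ converge near $0$, so their coefficients are at most $C^n$ in modulus. Thus $|s_{lk}|\le\ka^2(C\Lambda)^n$ for $n\ge2$. The second quantity in (c) is at most $(C\Lambda)^n$ for $n\ge1$. Since $\Lambda/|\Theta|\to0$, condition (c) holds.

Finally let $m=j+i$ with $0<i<p$, and let $w=m-\sigma$. The second divided difference of the fourth power at $w_-,w,w_+$ is
\[
\tfrac12\big(w_-^2+w^2+w_+^2+(w_-+w+w_+)^2\big)\ge\tfrac12w_+^2 .
\]
So \eqref{H} and \eqref{interp} give, eventually,
\[
\ka_m^2-H(w)\ge i(p-i)\big(\tfrac12T^2w_+^2-1\big)-C>0 .
\]
Since $\tau$ is increasing, $L_{mm}=\tau(\ka_m^2)-\tau(H(w))>0$. This is (d).
\end{proof}

\begin{lemm}\label{upper}
For large $p$, the function $\cD_p$ extends holomorphically from the real axis to the disc $|\zeta|\le p/100$. It satisfies $|\cD_p|\le p^{Cp}$ there.
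\end{lemm}

\begin{proof}
Let $w=w_\pm$ with $\zeta$ in this disc. Then $w=\pm\frac p2(1+\xi)$ with $|\xi|\le\frac1{50}$, so $\RE w^2\ge p^2/5$. For large $p$, the map $\varkappa\mapsto Tw^2\coth(h\varkappa)$ is a contraction of the disc $|\varkappa-Tw^2|\le1$. The square of its fixed point is holomorphic in $w$ and equals $H(w)$ for real $w$. This extends $H$, with $H(w)=T^2w^4+O(p^2)$.

Since $|(1+\xi)^4-1|<0.09$, formula \eqref{interp} gives
\[
\big|\ka_k^2/(Tp^2/4)^2-1\big|\le\tfrac1{10}.
\]
So the $\ka_k$ are holomorphic in $\zeta$ and $\RE\ka_k\ge Tp^2/5$. In particular no pole of $\tau$ is met, and $\cD_p$ is holomorphic. Moreover $|k|\le Cp^3$ and $|k-\sigma|\le p$. Lemma \ref{bottom} and \eqref{entries} now give $|L_{lk}|\le(Cp^3)^{n+1}$ for $l\ge k$. Each of the $2^{p-1}$ terms of \eqref{D} therefore has modulus at most $(Cp^3)^{2p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
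By Lemma \ref{lower}(A), the meromorphic function $\cD_p$ is not identically zero. So it has finitely many zeros in $[-p/2,p/2]$, and only finitely many resonances of each order are inactive. It remains to bound their number for large $p$.

At a resonance we have $|j|\le p^2$, because $\om_j<p$ and $\Omega(r)\ge\sqrt r$ for $r\ge1$. By \eqref{H}, \eqref{curve} and \eqref{diff},
\[
T^2p^3|\zeta|\le|H(w_+)-H(w_-)|+C=p\,|2j+p|+C .
\]
Thus all resonances have $|\zeta|\le C$. For large $p$ they lie within distance $2\sqrt p$ of the point $\zeta=\sqrt p$.

Apply Jensen's formula to $\cD_p$ on the disc with center $\sqrt p$ and radius $p/200$. By Lemmas \ref{lower}(B) and \ref{upper}, the number $n_p$ of zeros within distance $2\sqrt p$ of the center satisfies
\[
n_p\log\frac{p/200}{2\sqrt p}\le\log\frac{\max|\cD_p|}{|\cD_p(\sqrt p)|}\le Cp\log p .
\]
Hence $n_p\le C_hp$, and the proof is complete.
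\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\Omega(r)\le\sqrt{r/T}$, every integer $j$ with $|j|\le Tp^2/8$ belongs to $I_p(h)$ when $p$ is large. By Theorem \ref{main}(i) and (iv), all but $O(p)$ of these co-periodic resonances are active. So at least one is active for every large $p$. For each of them, one of $\ka_j,\ka_{j+p}$ is at least $Tp^2/4$, and therefore $\sqrt{\beta_*}\ge Tp^2/8-p$. We can thus choose $n$ active co-periodic resonances with distinct values of $\beta_*$. Theorem \ref{local} then gives (a).

The pairs $(2m+1,-m-1)$ and $(2,0)$ are resonances at every depth, as noted in the proof of Theorem \ref{main}(iii). Parts (i)--(iii) of Theorem \ref{main} applied to these pairs give (b) and (c).
\end{proof}

\end{document}
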